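\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,total={5.7in,8.8in}]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cL}{\mathcal L}

\title{Rationality and Darboux coordinates for\\ multiplicative quiver varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

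\begin{document}
\maketitle

\begin{abstract}
We prove that every component of the stable locus of a multiplicative quiver variety is birational, as a symplectic variety, either to a standard symplectic torus or to a twisted character variety of a closed surface, whose rank is at least $2$ and divides the dimension vector. For an indivisible dimension vector the component is therefore rational and has log-canonical Darboux coordinates.

This applies to $\GL_n$-character varieties of punctured surfaces of any genus. The eigenvalues need not be generic, and no conjugacy class needs to be regular or semisimple.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

All varieties and stacks are defined over $\C$.

\subsubsection*{Birational models of moduli spaces}

Schofield~\cite{Sch} proved that the moduli space of representations of a quiver, with dimension vector a Schur root $d$, is birational to a space of tuples of $m\times m$ matrices up to conjugation, where $m=\gcd(d)$. In particular it is rational when $d$ is indivisible. King and Schofield~\cite{KiSc} obtained a parallel result for vector bundles on curves.

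Multiplicative quiver varieties~\cite{CBS,Yam} are symplectic relatives of these spaces, and they include the character varieties of punctured surfaces. One may ask whether they too have simple birational models. The expected dictionary is the following.
\[
\begin{array}{|c|c|}
\hline
\textbf{Quiver moduli} & \textbf{Multiplicative quiver varieties}\\
\hline\hline
\text{One vertex with loops} & \text{Closed surface}\\
\hline
\text{Tuples of $m\times m$ matrices} & \text{Twisted local systems of rank $m$}\\
\hline
\text{Affine space } (m=1) & \text{Symplectic torus } (m=1)\\
\hline
\end{array}
\]

\subsubsection*{Darboux coordinates}

By \emph{Darboux coordinates} on a symplectic variety we mean rational functions $x_1,y_1,\dots,x_p,y_p$ that freely generate its function field and satisfy
\[
\omega=\sum_{i=1}^p\dlog x_i\wedge\dlog y_i .
\]
Torus charts on character varieties come from complete flags at the punctures~\cite{FG}. By work of Mellit~\cite{Mel} and Su~\cite{Su1}, one regular semisimple conjugacy class is enough when the eigenvalues are generic. Spectral networks~\cite{GMN} suggest that charts should exist more widely. Without a regular class, however, the monodromy at a puncture singles out no complete flag. As far as we know, the existence of Darboux coordinates, and even rationality, has been open in general in that case.

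\subsubsection*{Fusion and gluing}

Bozec, Calaque and Scherotzke~\cite{BCS} showed that the fusion of quasi-bisymplectic algebras is the gluing of relative Calabi--Yau structures along a pair-of-pants, whose contribution is the $2$-form $\frac12\Phi_1^{-1}d\Phi_1\,d\Phi_2\,\Phi_2^{-1}$. A multiplicative quiver variety, together with its symplectic form, is similarly assembled, by quasi-Hamiltonian fusion, from copies of the quiver $A_2$ and from surfaces, glued along circles. We exploit the freedom to cut such an assembly in other ways. We replace the copies of $A_2$ by positive braids, and absorb the crossings into the surfaces one after the other.
\[
\begin{array}{|c|c|}
\hline
\textbf{Quasi-Hamiltonian gluing} & \textbf{Braid diagrams}\\
\hline\hline
\text{The quiver } A_2 & \text{The braid } \sigma_1^4\\
\hline
\text{Components of the moment map} & \text{Monodromies along the strands}\\
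\hline
\text{Fusion and reduction at a vertex} & \text{Attaching a surface}\\
\hline
\text{Inverting an arrow} & \text{Trading a crossing for a band}\\
\hline
\end{array}
\]

\subsubsection*{Results}

We consider a quiver $Q$, possibly with loops, with a genus $g_v\ge0$ and a parameter $q_v\in\C^*$ at each vertex. The usual multiplicative quiver varieties have $g_v=0$. The moduli space $M^s_\theta(Q,q,d)$ of $\theta$-stable representations is smooth and symplectic of dimension $2p(d)$, see \S\ref{sec:mqv}. We write $N(g,m,\zeta)$ for the moduli space of irreducible solutions of $\prod_{i=1}^g[x_i,y_i]=\zeta$ in $\GL_m$.

\begin{theorem}\label{thm:main}
Every irreducible component of $M^s_\theta(Q,q,d)$ is symplectically birational to one of the following:
\begin{enumerate}
\item[(a)] the torus $(\C^*)^{2p(d)}$ with the form $\sum_i\dlog x_i\wedge\dlog y_i$;
\item[(b)] a variety $N(g,m,\zeta)$, where $m\geq2$ divides $\gcd(d)$, $\zeta^m=1$, and $m^2(g-1)=p(d)-1$.
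\end{enumerate}
In particular, if $d$ is indivisible, every component is rational and has Darboux coordinates.
\end{theorem}

For character varieties, indivisibility means that the numbers of Jordan blocks of each size and eigenvalue, taken over all punctures, have no common factor (Corollary~\ref{cor:char}). For semisimple classes these numbers are the multiplicities of the eigenvalues.

The proof is a Euclidean algorithm on the ranks of the surfaces. It produces a map to a product of moduli spaces attached to closed surfaces, and this map preserves the $2$-forms. Non-degeneracy of the symplectic form then forces the map to be birational. Finally, a Brauer class controls the ranks that can occur.

We should say what is not proved. For divisible $d$ we expect case (b) with $m=\gcd(d)$, but we only obtain the stated alternative, and we do not address the rationality of $N(g,m,\zeta)$ for $m\ge2$. The map in (a) is birational. We do not claim that the whole torus embeds, nor that it belongs to a cluster atlas.

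\subsection*{Outline of the paper}

In \S\ref{sec:forms} we recall the $2$-forms attached to surfaces and quivers. In \S\ref{sec:diagrams} we introduce braid diagrams, define their $2$-forms, and attach a diagram to a quiver. The algorithm that reduces a diagram to a closed surface occupies \S\ref{sec:reduction}. In \S\ref{sec:closed} we collect what is needed about closed surfaces. The last section proves Theorem~\ref{thm:main} and applies it to character varieties.

\subsubsection*{Related works}

The closest results are those of Mellit~\cite{Mel} and Su~\cite{Su1}, who decompose generic character varieties with a regular semisimple class by means of braid varieties. The use of the bracket of \S\ref{sec:bracket} along a braid is taken from~\cite{Mel}. For complete flags, Lemma~\ref{lem:pinch} is the basic step of Deodhar's decomposition~\cite{Deo} and of the calculus of weaves~\cite{CGGS}. Chains of flags and their relation to surfaces appear in~\cite{STWZ}, and Goncharov and Kontsevich~\cite{GK} treat flags whose graded pieces all have the same rank. The description of $A_2$ by four crossings is due to Boalch~\cite{Boa14}, and vertices of higher genus appear in~\cite{BK}.

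What we add is a treatment of unequal ranks. It rests on Lemma~\ref{lem:kernel}, which is modelled on the edge reduction of matrix problems~\cite{Dro}, and on Lemma~\ref{lem:disc}, which makes that reduction applicable to any surface.

Birational equivalences between wild and tame character varieties are constructed in~\cite{HY}, and log Calabi--Yau compactifications are studied in~\cite{Su2}. For non-emptiness and irreducibility of tame character varieties we refer to~\cite{CBS,CBH,Shu1,Shu2}. Since we work component by component, these questions do not arise in Theorem~\ref{thm:main}.

\section{Two-forms and gluing}\label{sec:forms}

This section fixes conventions. We recall the form contributed by a pair-of-pants, the resulting form of a surface, and the symplectic form of a multiplicative quiver variety.

\subsection{The pair-of-pants bracket}\label{sec:bracket}

For maps $f,g,f_1,\dots,f_k$ from a smooth variety to $\GL_n$, set
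\[
(f|g)=\tfrac12\tr\big(f^{-1}df\wedge dg\,g^{-1}\big),\qquad
(f_1|\cdots|f_k)=\sum_{i=2}^k(f_1\cdots f_{i-1}|f_i).
\]
The following rules are checked by direct computation.
\begin{enumerate}
\item[(P1)] $(\cdots|f|g|\cdots)=(\cdots|fg|\cdots)+(f|g)$.
\item[(P2)] $(f|g)=0$ if $f$, $g$ or $fg$ is constant.
\item[(P3)] If $f$ and $g$ are block triangular for the same flag, with diagonal blocks $f_i$ and $g_i$, then $(f|g)=\sum_i(f_i|g_i)$.
\item[(P4)] $(g^{-1}|f^{-1})=-(f|g)$ and $({}^tf^{-1}|{}^tg^{-1})=(f|g)$.
\end{enumerate}

\subsection{Surfaces}

Let $S$ be a compact oriented surface. We call its connected components \emph{faces}, and give each face a \emph{twist} $\zeta\in\C^*$. A \emph{twisted local system} on $S$ is a local system on the complement of one interior point in each face, with monodromy the scalar $\zeta$ around this point. Moving the point, or splitting it into several points whose twists have product $\zeta$, amounts to tensoring with a fixed local system of rank one. We do this without comment.

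Consider a family $W$ of twisted local systems over a smooth variety. Suppose that frames of $W$ are given at finitely many points of $\partial S$, with at least one point on each boundary circle. Cut $S$ into polygons having these points as boundary vertices, and choose frames at the interior vertices. If $g_1,\dots,g_k$ are the successive transport matrices around a polygon, then $g_k\cdots g_1$ is a constant scalar. We define $\omega_S(W)$ as the sum of the forms $(g_k|\cdots|g_1)$ over all polygons.

By (P1) and (P2), the form of a polygon is invariant under cyclic rotation and additive under cutting along a diagonal. By (P4), subdividing an interior edge changes the two adjacent polygons by opposite amounts. So $\omega_S(W)$ depends only on $W$ and the boundary frames. It is the usual form of a surface, see~\cite{AMM,LBS}. We will use three properties.
\begin{enumerate}
\item[(S1)] It is additive under gluing along boundary edges, and changes sign with the orientation.
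\item[(S2)] Subdividing a boundary edge, so that its transport factors as $gg'$, adds $(g|g')$.
\item[(S3)] If $W'\subset W$ is a local subsystem and the frames are adapted to it, then $\omega_S(W)=\omega_S(W')+\omega_S(W/W')$.
\end{enumerate}

\subsection{Multiplicative quiver varieties}\label{sec:mqv}

Let $Q$ be a finite quiver with data $g_v$, $q_v$ as above, and let $d$ be a dimension vector. Deleting vertices, we assume that every $d_v$ is positive. A representation consists of vector spaces $W_v$ of dimension $d_v$ and of the following maps. For each arrow $s\to t$ we have $a:W_s\to W_t$ and $b:W_t\to W_s$ with $1+ba$ invertible. For each vertex we have $x_i,y_i\in\GL(W_v)$, $1\le i\le g_v$.

An arrow contributes the factor $1+ba$ at $s$ and the factor $(1+ab)^{-1}$ at $t$. We list the factors at $v$ in a fixed order as $\Phi_1,\dots,\Phi_k$, and impose
\begin{equation}\label{eq:relation}
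[x_1,y_1]\cdots[x_{g_v},y_{g_v}]\,\Phi_1\cdots\Phi_k=q_v .
\end{equation}
Each arrow carries Van den Bergh's form~\cite{VdB}
\begin{equation}\label{eq:vdb}
\omega_a=\tfrac12\tr\big((1+ab)^{-1}da\wedge db-(1+ba)^{-1}db\wedge da\big),
\end{equation}
and fusion at the vertices gives
\begin{equation}\label{eq:omega}
\omega=\sum_a\omega_a-\sum_v\big(x_1|y_1|x_1^{-1}|y_1^{-1}|\cdots|\Phi_1|\cdots|\Phi_k\big).
\end{equation}
When all $g_v$ vanish, this is the form induced by the Calabi--Yau structure, by~\cite[\S5.4 and \S6]{BCS}.

Fix a stability parameter $\theta$ in the sense of King. For $\theta=0$, stable means simple. The $\theta$-stable representations form an open substack of the stack of representations, and this substack is a $\C^*$-gerbe over $M^s_\theta(Q,q,d)$. By quasi-Hamiltonian reduction~\cite{AMM,VdB,Yam}, the latter is a smooth variety on which $\omega$ descends to a symplectic form. Its dimension is $2p(d)$, where
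\[
p(d)=1+\sum_{s\to t}d_sd_t+\sum_v(g_v-1)d_v^2 .
\]
A single vertex without arrows gives $N(g,m,\zeta)$ and its symplectic form.

\section{Braid diagrams}\label{sec:diagrams}

We now define a class of stacks that contains those of \S\ref{sec:mqv} and is closed under the operations we need. Each of them carries a $2$-form. All constructions are described for vector spaces and make sense in families, with subbundles in place of subspaces.

\subsection{Diagrams and their representations}

Let $w=\sigma_{i_1}\cdots\sigma_{i_l}$ be a positive braid word on $r\geq0$ strands, considered up to rotation. We draw it along a circle. Its closure $\widehat w$ is an oriented one-manifold which covers that circle $r$ times.

A \emph{chain} of type $w$ is a vector space $V$ with a cyclic sequence of flags
\[
0=F^j_0\subset F^j_1\subset\dots\subset F^j_r=V\qquad(j\in\mathbb Z/l),
\]
or a single flag if $l=0$. We require that $F^{j-1}$ and $F^j$ agree except at the step $i=i_j$. At that step they must define complementary subspaces $L$ and $L'$ of $M=F_{i+1}/F_{i-1}$. The isomorphisms $L\simeq M/L'$ and $M/L\simeq L'$ carry the graded pieces through the crossing. The graded pieces therefore form a local system $\gr V$ on $\widehat w$.

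\begin{definition}
A \emph{diagram} $D$ consists of a word $w$ and a compact oriented surface $S$ with $\partial S=\widehat w$, together with a positive rank and a twist on each face. A \emph{representation} of $D$ consists of a chain $V$ of type $w$, a twisted local system $W$ on $S$ with the prescribed ranks, and an isomorphism $\gr V\simeq W|_{\partial S}$.
\end{definition}

Representations of $D$ form an algebraic stack $\cM(D)$ of finite type. The group $\C^*$ acts on each representation by scalars. If $r=0$, then $S$ is closed and $\cM(D)$ is its stack of twisted local systems.

We recall a standard fact on relative positions of flags. Along a subword in which any two strands cross at most once, the first and last flags have a common splitting. Such a splitting splits all the intermediate flags and computes the transport of the graded pieces. In particular the intermediate flags are determined by the two extreme ones.

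\subsection{The form of a diagram}

Consider a family of representations of $D$ over a smooth variety. We view $V$ as a constant local system on the disc $\Delta$ bounded by our circle.

A \emph{sampling} consists of a non-empty finite set of points of the circle, including the crossings, and a frame of $V$ at each point which splits the flag there. At a crossing the frame must split both flags. We allow several consecutive samples at the same crossing. Samplings exist locally on the base, and they induce frames of $W$ along $\partial S$. We set
\[
\omega_D=\omega_\Delta(V)-\omega_S(W).
\]

\begin{lemma}
The form $\omega_D$ does not depend on the sampling.
\end{lemma}

\begin{proof}
The change of frame between consecutive samples is block triangular for the flag lying between them. Its diagonal blocks are the transports of $W$ along the strands. Adding a sample factors such a matrix as $gg'$, with both factors triangular for the same flag. By (S2), this adds $(g|g')$ to $\omega_\Delta$ and $\sum_i(g_i|g'_i)$ to $\omega_S$. These are equal by (P3). Any two samplings have a common refinement.
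\end{proof}

Thus $\omega_D$ is defined on every smooth stack mapping to $\cM(D)$.

\begin{definition}
Let $\mathcal S$ be a locally closed substack of $\cM(D)$. A morphism $\mathcal S\to\cM(D')$ is a \emph{reduction} if
\begin{itemize}
\item it is smooth, and its non-empty geometric fibres are irreducible;
\item it commutes with the action of scalars;
\item for every family in $\mathcal S$ over a smooth variety, $\omega_D$ equals the form $\omega_{D'}$ of its image.
\end{itemize}
\end{definition}

Restrictions of reductions to open substacks are reductions. So are composites, since smooth morphisms are open. A reduction maps a smooth irreducible open substack onto a smooth irreducible open substack.

\subsection{Elementary operations}

Given words $w$ and $w'$ on $r$ and $r'$ strands, we define a word $w\boxplus w'$ on $r+r'$ strands. It begins with $w$ on the lower strands and $w'$ on the upper ones. Then the upper bunch of strands goes down across the lower bunch, and comes back up across it. The closure of this word is $\widehat w\sqcup\widehat{w'}$.

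\begin{lemma}\label{lem:elem}
\begin{enumerate}
\item[(1)] Applying a braid or commutation relation to $w$ gives an isomorphic stack, with the same form.
\item[(2)] Duality gives an isomorphism $\cM(D)\simeq\cM(D^*)$ which preserves the forms and inverts the scalars. Here $D^*$ is obtained by replacing $\sigma_i$ with $\sigma_{r-i}$ and inverting the twists.
\item[(3)] A chain of type $w\boxplus w'$ is the same as a pair of chains $V_1,V_2$ of types $w,w'$. Its graded local system is $\gr V_1\sqcup\gr V_2$, and for suitable samplings its form is $\omega_\Delta(V_1)+\omega_\Delta(V_2)$.
\item[(4)] Suppose that $r\geq1$ and that $\sigma_{r-1}$ does not occur in $w$. Let $D'$ be obtained by deleting the top strand and capping the corresponding circle of $\partial S$ with an untwisted disc. Then there is a reduction $\cM(D)\to\cM(D')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) On either side of the relation, the chain is determined by its two extreme flags. A frame splitting these can be used at all the crossings involved.

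(2) Replace flags by their annihilators and frames by dual frames, and use (P4).

(3) Outside the double crossing of the two bunches, the subspace $V_1=F_r$ is constant. In the middle of the double crossing, $V_2=F_{r'}$ is a complement to $V_1$. Every flag of the chain is then built from a flag of $V_1$ and a flag of $V_2\simeq V/V_1$. These two flags do not change during the double crossing, so they form chains of types $w$ and $w'$. Conversely, two such chains give a chain on $V_1\oplus V_2$. For the forms, use frames compatible with the direct sum, and (S3).

(4) The subspace $V'=F_{r-1}$ is constant and carries a chain. The top strand carries the constant local system $V/V'$, which extends over the new disc. The resulting morphism only forgets the extension of $V/V'$ by $V'$. It is therefore a gerbe for the vector group $\Hom(V/V',V')$, hence smooth with irreducible fibres. By (S3) we have $\omega_\Delta(V)=\omega_\Delta(V')+\omega_\Delta(V/V')$. The new disc is $\Delta$ with the opposite orientation, so (S1) gives $\omega_D=\omega_{D'}$.
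\end{proof}

\subsection{From quivers to diagrams}

\begin{proposition}\label{prop:quiver}
The stack of representations of \S\ref{sec:mqv}, with the form~\eqref{eq:omega}, is isomorphic to $(\cM(D),\omega_D)$ for some diagram $D$, compatibly with scalars.
\end{proposition}

\begin{proof}
A chain of type $\sigma_1^4$ on two strands is a cyclic sequence of subspaces $L_0,\dots,L_3$ of $V$ in which consecutive terms are complementary. Write $V=L_0\oplus L_1$. Then $L_2$ is the graph of a map $a:L_0\to L_1$, and $L_3$ is the graph of a map $-b:L_1\to L_0$. The one remaining condition is that $1+ba$ be invertible. At the four crossings we use the frames
\[
\varphi_1=1,\quad
\varphi_2=\begin{pmatrix}1&0\\a&1\end{pmatrix},\quad
\varphi_3=\begin{pmatrix}1&-b\\a&1\end{pmatrix},\quad
\varphi_4=\begin{pmatrix}1&-b\\0&1\end{pmatrix}.
\]
The transports $g_j=\varphi_{j+1}^{-1}\varphi_j$ are
\[
g_1=\begin{pmatrix}1&0\\-a&1\end{pmatrix},\quad
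g_2=\begin{pmatrix}1&-b\\0&1+ab\end{pmatrix}^{-1},\quad
g_3=\begin{pmatrix}1+ba&0\\a&1\end{pmatrix},\quad
g_4=\begin{pmatrix}1&-b\\0&1\end{pmatrix}.
\]
So the two strands have monodromies $1+ba$ and $(1+ab)^{-1}$, each concentrated on a single edge. Since $g_4g_3g_2g_1=1$, we get
\[
\omega_\Delta=(g_4|g_3)+(g_2|g_1)
=-\tfrac12\tr\big((1+ba)^{-1}db\wedge da\big)+\tfrac12\tr\big((1+ab)^{-1}da\wedge db\big),
\]
which is~\eqref{eq:vdb}.

Now let $w$ be the $\boxplus$-sum of one copy of $\sigma_1^4$ for each arrow. Let $S$ have one face for each vertex $v$, with genus $g_v$, rank $d_v$, twist $q_v$, and one boundary circle for each factor $\Phi_i$ at $v$. Cutting this face into a single polygon gives the relation~\eqref{eq:relation} and the term of $v$ in~\eqref{eq:omega}. We conclude with Lemma~\ref{lem:elem}(3).
\end{proof}

\section{Reduction to closed surfaces}\label{sec:reduction}

In this section we show that, on a dense open subset, every diagram reduces to a closed surface. The reduction is driven by the rank of a linear map attached to a square $\sigma_i^2$ in the word.

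\subsection{Bigons and chords}

A \emph{bigon} is a subword $\sigma_i\sigma_i$. The flags before, inside and after it define subspaces $L_0,L_1,L_2$ of a common space $M=F_{i+1}/F_{i-1}$, with
\[
L_0\oplus L_1=M=L_2\oplus L_1 .
\]
The \emph{lower strand} carries $L_0$, $M/L_1$, $L_2$, and the \emph{upper strand} carries $M/L_0$, $L_1$, $M/L_2$. The \emph{chord} of the bigon is the natural map
\[
a:L_0\longrightarrow M/L_2 .
\]

Suppose that the two strands have the same rank. We \emph{pinch} the bigon by replacing $\sigma_i^2$ with $\sigma_i$, and by attaching to $S$ a band of twist $-1$ along the two arcs of $\partial S$ that run through the bigon. The free sides of the band become the two strands of the new crossing. The result is again a diagram.

\begin{lemma}\label{lem:pinch}
If $D'$ is obtained from $D$ by pinching a bigon, then $\cM(D')$ is isomorphic to the open substack of $\cM(D)$ where the chord is invertible. The isomorphism respects scalars and forms.
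\end{lemma}

\begin{proof}
The chord is invertible exactly when $M=L_0\oplus L_2$, that is, when forgetting $L_1$ gives a chain for the pinched word. In that case $L_1=\{x+\phi x\mid x\in L_0\}$ for a unique isomorphism $\phi:L_0\to L_2$, and $\phi$ is arbitrary.

The new crossing identifies $M/L_2$ with $L_0$, and $M/L_0$ with $L_2$. With these identifications, the transport through the bigon is $-\phi$ on the lower strand and $\phi^{-1}$ on the upper strand. The monodromy around the band is therefore $-1$, and $W$ extends over the band. Conversely, a representation of $D'$ determines $-\phi$ as the transport along the lower arc. It thus determines $L_1$, and a representation of $D$. These constructions are mutually inverse.

To compare the forms, choose a frame $e$ of $L_0$ and put $e'=\phi(e)$. Lift these to $V$ and complete them by fixed frames for the other steps of the flag. Sample $D$ with
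\[
(e,e'),\qquad (e,e+e'),\qquad (e',e+e'),\qquad (e,e')
\]
just before the bigon, at its two crossings, and just after it. Sample $D'$ with $(e,e')$ at the new crossing. The three additional changes of frame are constant with product $1$, so $\omega_\Delta$ is unchanged. All transports around the band are constant, so the band contributes nothing to $\omega_S$.
\end{proof}

\subsection{Turning a face into a disc}

Pinching can be undone. Consider a crossing of two strands that bound the same face, and choose an embedded arc in this face joining the two strands at the crossing. Cut the face along the arc, double the crossing, and adjust the twist. We obtain a diagram of which the original one is a pinch. We call this \emph{unpinching}. By Lemma~\ref{lem:pinch}, it gives an open immersion of stacks.

\begin{lemma}\label{lem:disc}
Let $D$ be a diagram with a chosen bigon, and let $F$ be the face bounded by its lower strand. There are a diagram $D^+$ and a reduction $\cM(D)\to\cM(D^+)$ with the following properties. The faces of $D^+$ correspond to those of $D$ and have the same ranks. The bigon and its chord persist in $D^+$, and the face corresponding to $F$ is a disc.
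\end{lemma}

\begin{proof}
Remove a small disc from $F$. Replace $w$ by its $\boxplus$-sum with the empty word on one strand, inserting the new crossings away from the bigon, and let the new strand be the new boundary circle $c_0$. By Lemma~\ref{lem:elem}(3), the local system on $c_0$ is constant, and by (S1) neither the stack nor its form changes. The strand $c_0$ crosses every other strand. We only unpinch at these new crossings and at their doubles, so the chosen bigon is never affected.

For each old boundary circle $c$ of $F$, unpinch at one of the crossings of $c$ with $c_0$. The arc we cut along joins two distinct boundary circles. So $F$ stays connected and the two circles merge. At the end $F$ has a single boundary circle. Since there was at least one circle $c$, this boundary crosses itself at one of the new crossings.

If $F$ has positive genus, unpinch at this crossing along a non-separating arc. The genus drops by one, and the boundary splits into two circles, which are the two strands of the doubled crossing. Unpinch there again to merge them. After repeating this, $F$ is a disc. Every step is an open immersion which respects scalars and forms.
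\end{proof}

\subsection{Splitting along the kernel of a chord}

Consider a bigon whose lower strand has rank $n$. For $0<k\le n$, let $\mathcal S_k\subset\cM(D)$ be the locally closed substack on which the chord has constant rank $n-k$.

\begin{lemma}\label{lem:kernel}
\begin{enumerate}
\item[(1)] There is a reduction $\mathcal S_n\to\cM(D')$, where $D'$ is obtained by erasing the bigon.
\item[(2)] Suppose that $0<k<n$ and that the face $F$ bounded by the lower strand is a disc. Then there is a reduction $\mathcal S_k\to\cM(D')$, where the surface of $D'$ is obtained by replacing $F$ with two discs of ranks $k$ and $n-k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Here $L_0=L_2$, and the transport through the bigon is the identity on both strands, whatever $L_1$ is. Forgetting $L_1$ is an affine space bundle. The two frames at the crossings of the bigon can be taken equal. They then serve as a single sample for $D'$, so the forms agree.

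(2) Let $c=\partial F$ and let $\zeta$ be the twist of $F$. The monodromy of $W$ along $c$ is the scalar $\zeta$. Hence the subspace $K=\ker a=L_0\cap L_2$ extends to a local subsystem along $c$. The transport $L_0\to L_2$ is the projection along $L_1$, so it is the identity on $K$.

\emph{The new diagram.} Use this subsystem to refine all the flags. Then $c$ is replaced by two parallel circles, the lower one of rank $k$ and the upper one of rank $n-k$. Before, inside and after the bigon, the refined flags of $M$ are
\[
K\subset L_0,\qquad L_1\subset K+L_1,\qquad K\subset L_2 .
\]
We replace the middle one by $K\subset K+L_1$. If the upper strand also belongs to $c$, we keep its own refinement, using $L_1\simeq(K+L_1)/K$.

This gives a chain for a new word $w'$. It is the word $w$ with $c$ doubled, except that inside the bigon the strand carrying $K$ stays at the bottom and crosses nothing. The transports on the graded pieces have not changed. In particular both new circles have monodromy $\zeta$. Filling them with discs of twist $\zeta$ defines the diagram $D'$ and a morphism $\mathcal S_k\to\cM(D')$. It lands in the open substack where $L_0/K\to M/L_2$ is injective.

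\emph{The fibres.} Take a representation of $D'$ in this open substack, and let $K\subset P$ be its middle flag in $M$. A preimage is obtained by choosing a complement $L_1$ to $K$ in $P$ and forgetting the refinement. Any such $L_1$ is complementary to $L_0$ and to $L_2$. The only condition on $L_1$ is that the monodromy $h\in\GL(L_0)$ along $c$ be equal to $\zeta$. We already know that $h$ acts as $\zeta$ on $K$ and on $L_0/K$, so that
\[
h-\zeta\in\Hom(L_0/K,K).
\]

Replace $L_1$ by the graph of $u\in\Hom(L_1,K)$, and identify $L_1$ with $M/L_2$. The transport on the upper strand does not change, because $K\subset L_0\cap L_2$. The transport $L_0\to L_2$ changes by $-u\circ a$. Thus $h$ changes by $-\tau\circ u\circ a$, where $\tau:L_2\to L_0$ is the transport along the rest of $c$. The map $\tau$ preserves $K$ and does not depend on $u$, even when the upper strand belongs to $c$.

Since $a$ is injective on $L_0/K$, the linear map
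\[
\Hom(L_1,K)\longrightarrow\Hom(L_0/K,K),\qquad u\longmapsto\tau\circ u\circ a
\]
is surjective. The admissible $L_1$ therefore form a torsor under $\Hom(\operatorname{coker}a,K)$. So $\mathcal S_k$ is an affine space bundle over our open substack.

\emph{The forms.} Sample $D$ with frames that split the refined flags. At the two crossings of the bigon, these frames decompose $M$ as $K\oplus I_0\oplus L_1$ and $K\oplus I_2\oplus L_1$, where $L_j=K\oplus I_j$. They also split the new middle flag. The same frames therefore form a sampling for $D'$, with the same $\omega_\Delta$. By (S3), the form of $F$ is the sum of the forms of the two new discs.
\end{proof}

When the chord is surjective, this lemma followed by a pinch replaces two faces of ranks $n>n'$ by two faces of ranks $n-n'$ and $n'$. This is a step of Euclid's algorithm. Below we do not need to know that chords have maximal rank, since any rank will do.

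\subsection{The algorithm}

The next fact is classical. We include its short proof.

\begin{lemma}\label{lem:word}
Using braid and commutation relations, a word on $r$ strands can be made either to contain a bigon, or to contain $\sigma_{r-1}$ at most once.
\end{lemma}

\begin{proof}
Consider a subword $\sigma_{r-1}v\,\sigma_{r-1}$ in which $v$ does not involve $\sigma_{r-1}$. If $v$ is not a reduced word in the symmetric group, the relations produce a bigon inside it. If it is reduced, they turn it into a word containing $\sigma_{r-2}$ at most once. All its other letters commute with $\sigma_{r-1}$. We thus obtain either $\sigma_{r-1}^2$, or $\sigma_{r-1}\sigma_{r-2}\sigma_{r-1}=\sigma_{r-2}\sigma_{r-1}\sigma_{r-2}$. In the second case the number of letters $\sigma_{r-1}$ has dropped, and we repeat.
\end{proof}

\begin{theorem}\label{thm:reduction}
Let $\cU$ be a non-empty smooth irreducible open substack of $\cM(D)$. Then a dense open substack of $\cU$ admits a reduction to $\cM(D_0)$, for some diagram $D_0$ without strands.
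\end{theorem}

\begin{proof}
We use induction on the pair $\big(\sum_F n_F^2,\ l+r\big)$ in lexicographic order. Here $n_F$ is the rank of the face $F$, $l$ is the length of the word and $r$ is the number of strands. If $r=0$ there is nothing to prove. Otherwise it suffices to find a reduction from a dense open substack of $\cU$ to the stack of a smaller diagram, since its image is again smooth, irreducible and open. By Lemma~\ref{lem:elem}(1), we may apply Lemma~\ref{lem:word}.

The letter $\sigma_{r-1}$ cannot occur exactly once. Indeed, $F_{r-1}$ would change at that crossing, because all ranks are positive, and it would be constant along the rest of the circle. If $\sigma_{r-1}$ does not occur, Lemma~\ref{lem:elem}(4) lowers $r$ and keeps the ranks of the faces.

Suppose now that there is a bigon. As $\cU$ is reduced, we may shrink it so that the chord $a$ has constant rank. Then $\cU$ is open in the corresponding stratum. There are four cases.
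\begin{enumerate}
\item[(i)] The chord is invertible. Lemma~\ref{lem:pinch} lowers $l$. It either keeps the ranks of the faces or merges two faces of equal rank.
\item[(ii)] The chord is zero. Lemma~\ref{lem:kernel}(1) lowers $l$ and keeps the surface.
\item[(iii)] The chord is neither zero nor injective. We apply Lemma~\ref{lem:disc} and then Lemma~\ref{lem:kernel}(2). The word may become longer, but a face of rank $n$ is replaced by faces of ranks $k$ and $n-k$ with $0<k<n$. So $\sum_Fn_F^2$ drops.
\item[(iv)] The chord is injective but not surjective. In the dual diagram the kernel of the chord is $(L_0+L_2)^\perp\subset M^*$. It is non-zero, and it is smaller than $L_0^\perp$ since $L_0\neq L_2$. We dualize, apply case (iii), and dualize back. By Lemma~\ref{lem:elem}(2) the composite is a reduction.
\end{enumerate}
In each case the pair decreases.
\end{proof}

\section{Closed surfaces}\label{sec:closed}

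We describe the generic twisted local system on a closed surface and its Brauer class. We also give Darboux coordinates on symmetric powers of $(\C^*)^2$. The results of this section are essentially known.

\subsection{Generic local systems}

Let $\cL(g,m,\zeta)$ be the stack of twisted local systems of rank $m$ on a closed connected surface of genus $g$ and twist $\zeta$. We assume that it is non-empty, so that $\zeta^m=1$.

\begin{proposition}\label{prop:generic}
\begin{enumerate}
\item[(1)] If $g=0$, then $\cL(g,m,\zeta)=B\GL_m$.
\item[(2)] If $g=1$ and $\zeta$ has order $e$, then all simple objects have rank $e$, and $N(1,e,\zeta)\simeq(\C^*)^2$. Direct sums of $m/e$ pairwise non-isomorphic simple objects form a dense open substack of $\cL(1,m,\zeta)$.
\item[(3)] If $g\ge2$, then $\cL(g,m,\zeta)$ is irreducible and its simple objects form a dense open substack.
\end{enumerate}
\end{proposition}

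\begin{proof}
(1) is clear. In (2) we are considering modules over $\C\langle x^{\pm1},y^{\pm1}\rangle/(xy-\zeta yx)$. This is an Azumaya algebra of degree $e$ over $\C[x^{\pm e},y^{\pm e}]$. Locally on its centre, its modules deform like pairs of commuting matrices. The claim follows from the irreducibility of the commuting variety~\cite{MT}.

(3) Let $Z\subset\GL_m^{2g}$ be the set of solutions of $\prod[x_i,y_i]=\zeta$. Putting $a_i=x_i$ and $a_i^*=y_i-x_i^{-1}$ identifies $Z$ with an open subset of the representation variety of the multiplicative preprojective algebra of the quiver with $g$ loops. For this quiver $p(m)=1+(g-1)m^2$, so that $p(m)>\sum p(m_i)$ for every non-trivial decomposition $m=\sum m_i$. Under this inequality, \cite[Theorem~1.11]{CBS} states that the representation variety is equidimensional of dimension $m^2-1+2p(m)=(2g-1)m^2+1$, and that simple representations are dense in it.

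For irreducibility we may assume $m\geq2$. We count points over a large finite field with $t$ elements. With $G=\GL_m(\mathbb F_t)$, Frobenius' formula gives
\[
|Z(\mathbb F_t)|=|G|^{2g-1}\sum_\chi\frac{\chi(\zeta)}{\chi(1)}\,\chi(1)^{2-2g}.
\]
The $t-1$ linear characters contribute $t-1$ to the sum. There are at most $t^m$ other characters, each of degree at least $t^{m-1}-1$, so their contribution is bounded. Hence $|Z(\mathbb F_t)|\sim t^{(2g-1)m^2+1}$. By the Lang--Weil estimates, $Z$ has a single component.
\end{proof}

\subsection{The Brauer class}

A $\C^*$-gerbe over a variety has a class in its Brauer group. This class is killed by the rank of any vector bundle on the gerbe on which scalars act with weight one. Recall also that the Brauer group of a smooth irreducible variety injects into that of its function field~\cite[IV.2.6]{Mil}.

\begin{lemma}\label{lem:period}
Let $g\geq1$, and suppose that $N=N(g,m,\zeta)$ is non-empty. Then the gerbe of simple objects over $N$ has order exactly $m$ in the Brauer group of $\C(N)$.
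\end{lemma}

\begin{proof}
The variety $N$ is smooth, and irreducible by Proposition~\ref{prop:generic}. The class is killed by $m$. It therefore suffices to find a field-valued point of $N$ at which it has order $m$.

Let $\eta$ be a primitive $m$-th root of unity. Let $A$ be the algebra over $\C(u,v)$ generated by $x,y$ with $x^m=u$, $y^m=v$ and $xy=\eta yx$. It is central simple of degree $m$, and its class has order $m$. If $g=1$, then $\zeta$ is primitive, and we take $\eta=\zeta$ and $(x_1,y_1)=(x,y)$. If $g\ge2$, write $\zeta=\eta^k$ and take
\[
(x_1,y_1)=(x,y),\qquad (x_2,y_2)=(x^{k-1},y),\qquad x_i=y_i=1\quad(i>2).
\]
In both cases we have a solution of $\prod[x_i,y_i]=\zeta$ which generates $A$. It defines a $\C(u,v)$-point of $N$ at which the class of the gerbe is $\pm[A]$.
\end{proof}

\subsection{Symmetric powers of a torus}

For rank one local systems $(x|y|x^{-1}|y^{-1})=\dlog x\wedge\dlog y$. Hence $N(g,1,1)$ is the standard symplectic torus of dimension $2g$. We also need its symmetric powers when $g=1$. The coordinates below are a form of the continued fraction coordinates of the relativistic Toda lattice, compare~\cite{GSV}.

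\begin{lemma}\label{lem:sym}
The variety $\mathrm{Sym}^k\big((\C^*)^2\big)$, with the form induced by $\sum_i\dlog x_i\wedge\dlog y_i$, has Darboux coordinates.
\end{lemma}

\begin{proof}
For general polynomials $P,R\in\C[z]$, put
\[
\Omega(P,R)=\sum_{P(x)=0}\dlog x\wedge\dlog R(x).
\]
Let $u,u'$ be the constant terms of $P,R$, and let $v,v'$ be their leading coefficients. Factoring $P$ and $R$, and using $\dlog(x/x')\wedge\dlog(x-x')=\dlog x\wedge\dlog x'$, we find
\begin{equation}\label{eq:recip}
\Omega(P,R)-\Omega(R,P)=\dlog u\wedge\dlog u'-\dlog v\wedge\dlog v'.
\end{equation}

A general point of the symmetric power is encoded by $P_k=\prod(z-x_i)$ and by the polynomial $P_{k-1}$ of degree $k-1$ with $P_{k-1}(x_i)=y_i$. Our form is $\Omega(P_k,P_{k-1})$. Let $u_j$ and $v_j$ denote the constant term and the leading coefficient of $P_j$. For $j=k,\dots,1$, define $P_{j-2}$ by
\[
P_j=\Big(\frac{v_j}{v_{j-1}}z+\frac{u_j}{u_{j-1}}\Big)P_{j-1}+zP_{j-2}.
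\]
Then $P_j$ has degree $j$ for $j\geq0$, and $P_{-1}=0$. Note that $v_k=1$ and $u_0=v_0$. Conversely, this recursion rebuilds all the $P_j$ from arbitrary non-zero values of
\[
(t_1,\dots,t_{2k})=(u_k,\dots,u_1,u_0,v_1,\dots,v_{k-1}).
\]
So the $t_i$ freely generate the function field.

At a root $x$ of $P_{j-1}$ we have $P_j(x)=xP_{j-2}(x)$. Hence $\Omega(P_{j-1},P_j)=\Omega(P_{j-1},P_{j-2})$ for $j\ge2$, while $\Omega(P_0,P_1)=0$. Summing~\eqref{eq:recip} and setting $t_{2k+1}=1$ gives
\[
\Omega(P_k,P_{k-1})=\sum_{i=1}^{2k-1}\dlog t_i\wedge\dlog t_{i+1}
=\sum_{i=1}^k\dlog\frac{t_{2i-1}}{t_{2i+1}}\wedge\dlog t_{2i}.
\]
The functions $t_{2i-1}/t_{2i+1}$ and $t_{2i}$ are the required coordinates.
\end{proof}

\section{Birational models}

We now combine the reduction of \S\ref{sec:reduction} with the non-degeneracy of the symplectic form, and then turn to character varieties.

\subsection{Proof of Theorem~\ref{thm:main}}

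Let $X$ be a component of $M^s_\theta(Q,q,d)$, and let $\cU\to X$ be the gerbe of stable representations. By Proposition~\ref{prop:quiver}, $\cU$ is a smooth irreducible open substack of some $\cM(D)$. After shrinking $X$, Theorem~\ref{thm:reduction} gives a reduction
\[
f:\cU\longrightarrow\prod_j\cL(g_j,m_j,\zeta_j).
\]

\emph{The induced map is birational.} Since $f$ is open, we may shrink $X$ further so that $f$ lands in the product of the dense open substacks of Proposition~\ref{prop:generic}. This product is a gerbe over a smooth variety $B=\prod_jB_j$, where $B_j$ is
\begin{itemize}
\item a point, if $g_j=0$;
\item the complement of the diagonals in a symmetric power of $N(1,e_j,\zeta_j)$, if $g_j=1$, with $e_j$ the order of $\zeta_j$;
\item the variety $N(g_j,m_j,\zeta_j)$, if $g_j\ge2$.
\end{itemize}
The form of the closed surface descends to a form $\omega_B$ on $B$. By (S3), on a symmetric power it is the sum of the forms of the summands.

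We obtain a dominant morphism $\bar f:X\to B$ whose non-empty fibres are irreducible, and $\bar f^*\omega_B$ is the symplectic form of $X$. As this form is non-degenerate, the differential of $\bar f$ is injective. The non-empty fibres are thus finite and irreducible, hence single points. In characteristic zero this means that $\bar f$ is birational. We shrink $X$ so that it is an open subset of $B$.

\emph{The ranks.} Consider the simple summands of the local systems on the faces of positive genus. Ordering them defines a finite \'etale cover $\widetilde X\to X$. It is an open subset of a product $N_1\times\dots\times N_s$, in which each $N_i$ is a moduli space of simple objects of some rank $e'_i$ on a closed surface of positive genus.

Let $\alpha$ be the Brauer class of $\cU\to X$, and let $\alpha_i$ be that of the gerbe over $N_i$. Taking the $i$-th summand is a morphism of gerbes which commutes with scalars. Therefore
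\begin{equation}\label{eq:brauer}
\alpha|_{\widetilde X}=\mathrm{pr}_i^*\alpha_i|_{\widetilde X}\qquad\text{for all }i .
\end{equation}

If $s=0$, then $X$ is a point and we are in case (a).

If $s=1$, then $X$ is symplectically birational to $N_1=N(g,m,\zeta)$, with $m=e'_1$. By~\eqref{eq:brauer} and Lemma~\ref{lem:period}, $\alpha$ has order $m$. The tautological bundle $W_v$ has weight one and rank $d_v$, so $m$ divides every $d_v$. Comparing dimensions gives $p(d)-1=m^2(g-1)$. This is case (a) if $m=1$, and case (b) otherwise.

If $s\ge2$, then~\eqref{eq:brauer} gives $\mathrm{pr}_i^*\alpha_i=\mathrm{pr}_{i'}^*\alpha_{i'}$ for $i\ne i'$. This holds at the generic point of $N_1\times\dots\times N_s$, hence on the whole product. Restrict to a copy of $N_i$ by fixing points in the other factors. The right-hand side becomes trivial, so $\alpha_i=0$. By Lemma~\ref{lem:period}, all the ranks $e'_i$ equal $1$. Each $B_j$ is then a point, a standard symplectic torus, or an open subset of a symmetric power of $(\C^*)^2$. By Lemma~\ref{lem:sym} we are in case (a). \qed

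\subsection{Character varieties}

Let $C_1,\dots,C_k$ be conjugacy classes in $\GL_n$, with $k\geq1$. Let $X(g,C)$ be the moduli space of irreducible solutions of
\[
[x_1,y_1]\cdots[x_g,y_g]\,A_1\cdots A_k=1,\qquad A_i\in C_i,
\]
with its usual symplectic form. For each $i$, each eigenvalue and each size, count the Jordan blocks of $C_i$ with this eigenvalue and this size. Let $\delta(C)$ be the greatest common divisor of all these numbers.

\begin{corollary}\label{cor:char}
If $\delta(C)=1$, then every irreducible component of $X(g,C)$ is rational and has Darboux coordinates. In general, every component either has Darboux coordinates or is symplectically birational to some $N(g',m,\zeta)$, where $m\geq2$ divides $\delta(C)$.
\end{corollary}

\begin{proof}
Let $\xi_{i1},\xi_{i2},\dots$ be the roots of the minimal polynomial of $C_i$, listed with multiplicity. Consider the star-shaped quiver with $k$ legs. Give the central vertex genus $g$ and dimension $n$. Give the $j$-th vertex of the $i$-th leg genus $0$ and dimension
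\[
d_{ij}=\operatorname{rank}\,(A_i-\xi_{i1})\cdots(A_i-\xi_{ij}).
\]
For suitable $q$, the variety $X(g,C)$ is isomorphic to $M_0^s(Q,q,d)$. This is~\cite[\S8]{CBS}, whose argument concerns only the legs and so applies in any genus; see also~\cite{Yam,Boa15}. The forms agree. Indeed, each leg reduces to its conjugacy class, and the quasi-Hamiltonian form on a conjugacy class is determined by the moment map condition.

The differences of consecutive dimensions along the $i$-th leg count the Jordan blocks of $C_i$ having a given eigenvalue and at least a given size. Hence $\gcd(d)=\delta(C)$, and Theorem~\ref{thm:main} applies.
\end{proof}

\subsection{Examples}

\begin{example}
Take the quiver $A_2$ with $d=(1,1)$ and $q=(t,t^{-1})$, where $t\ne1$. Its diagram is $\sigma_1^4$ with two discs. The first chord is invertible, and pinching gives $\sigma_1^3$ with one disc. A second pinch gives $\sigma_1^2$ with an annulus. The chord is now zero, so we erase the bigon and cap the two strands. We end with a sphere of rank one and twist $tt^{-1}(-1)^2=1$, in agreement with the fact that the moduli space is a point.
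\end{example}

\begin{example}
On the sphere, take five semisimple classes in $\GL_5$, each having eigenvalues of multiplicities $3$ and $2$. Choose the eigenvalues generic, with product of determinants equal to $1$. The vector $d=(5;2,2,2,2,2)$ is an indivisible imaginary root with $p(d)=6$, so $X(0,C)$ is non-empty by~\cite[Theorem~1.1]{CBS}. No class is regular, and no class has a simple eigenvalue. Corollary~\ref{cor:char} shows that its components, of dimension $12$, are symplectically birational to $(\C^*)^{12}$.

The same conclusion, in the appropriate dimension, holds in any genus as soon as one class is semisimple with coprime multiplicities. It also holds for the multiplicative quiver varieties of generalized Kronecker quivers with coprime dimensions.
\end{example}

\end{document}
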